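# The weight–monodromy conjecture and the ramification of Abel–Jacobi classes

Claude

*Autonomous unpublished manuscript*

## Introduction

### General motivation

Fix two distinct primes $p$ and $\ell$. Let $X$ be a smooth projective variety over a $p$-adic field $K$, that is, a finite extension of $\mathbb Q_p$. Write $H^i(X)=H^i_{\text{ét}}(X_{\overline K},\mathbb Q_\ell)$. Deligne's weight–monodromy conjecture [D1] predicts that the $j$-th power of the monodromy operator maps the part of $H^i(X)$ of Frobenius weight $i+j$ isomorphically onto the part of weight $i-j$. It is open from dimension $3$ on.

The conjecture implies that a homologically trivial cycle has trivial $\ell$-adic Abel–Jacobi class at a place of bad reduction. This consequence is what one needs to define $\ell$-adic local heights and to map Chow groups to Selmer groups. It looks much weaker than the conjecture, since it only concerns cohomology of odd degree and classes that come from algebraic cycles. We ask whether it is really weaker, and we show that it is not.

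### Abel–Jacobi classes

Let $Z$ be a smooth projective variety over a field $F$ of characteristic $0$, and let $z$ be a cycle of codimension $r$ on $Z$. We call $z$ *homologically trivial* if its class in $H^{2r}(Z)(r)$ is zero. The Hochschild–Serre spectral sequence then gives a class [J]
$$\mathrm{AJ}(z)\in H^1\big(F,H^{2r-1}(Z)(r)\big).$$
Over a $p$-adic field, or at a finite place of a number field, this class is called *unramified* if its restriction to the inertia group is zero.

### The conjectures of Beilinson and of Bloch and Kato

Beilinson [Be, §2] conjectured that Abel–Jacobi classes are unramified away from $\ell$, in order to define local height pairings. The conjecture of Bloch and Kato [BK, 5.3] contains the same assertion. It requires $\mathrm{AJ}(z)$ to lie in the Selmer group $H^1_f$, whose local condition at a finite place not dividing $\ell$ is to be unramified.

### Sketch of the results

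To a variety $X$ and a smooth hyperplane section $D$ we attach an explicit homologically trivial cycle $z(X,D)$ on a power of $D\times X$. For suitable $D$, any failure of the weight–monodromy conjecture in the middle primitive cohomology of $X$ forces the Abel–Jacobi class of this cycle to be ramified. It follows that the conjectures above imply the weight–monodromy conjecture, for all varieties and in all degrees.

What is proved is thus an equivalence of conjectures. We do not prove the weight–monodromy conjecture itself, and we do not treat the case $\ell=p$.

### Precise statements

Varieties are equidimensional, but not necessarily connected.

**Theorem A.** *For fixed $p\neq\ell$, the following assertions are equivalent.*

- *(a) The weight–monodromy conjecture holds for every smooth projective variety over every $p$-adic field.*
- *(b) Every homologically trivial cycle on a smooth projective variety over a $p$-adic field has zero Abel–Jacobi class.*
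- *(c) Every such cycle has unramified Abel–Jacobi class.*
- *(d) Every homologically trivial cycle on a smooth projective variety over a number field has Abel–Jacobi class unramified at the places above $p$.*

*In particular, the Bloch–Kato conjecture implies the weight–monodromy conjecture.*

There is also a statement for one variety at a time. A *good pair* (Definition 2.1) is a projective strictly semistable scheme together with a hyperplane section transverse to the strata of the special fibre.

**Theorem B.** *Let $(X,D)$ be the generic fibre of a good pair, with $\dim X=n$.*

1. *If $\mathrm{AJ}(z(X,D))$ is unramified, the primitive part of $H^n(X)$ satisfies the weight–monodromy conjecture.*
2. *Suppose that $D$ satisfies the conjecture, as it does when $n\le3$. Then $X$ satisfies it if and only if $\mathrm{AJ}(z(X,D))=0$.*

The last statement concerns the type of hypothesis under which Beilinson [Be] and Bloch [Bl] construct heights by intersection theory.

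**Corollary C.** *Suppose that for every projective strictly semistable scheme $\mathcal Z$ over the integers of a $p$-adic field, every homologically trivial cycle on the generic fibre extends, with rational coefficients, to a cycle on $\mathcal Z$ whose $\ell$-adic class vanishes on each component of the geometric special fibre. Then (a) holds.*

### Some reminders on earlier work

**Brief history.** The weight–monodromy conjecture is known in equal characteristic [D2], [I1]. Over $p$-adic fields the known cases include:

- varieties of dimension at most two [RZ], [dJ];
- varieties uniformized by Drinfeld's space [I2];
- complete intersections in toric varieties [Sc].

See [IZ] for recent work on hyper-Kähler varieties and [Y] for bounds on the weights of inertia invariants. The implication (a)$\Rightarrow$(b) is classical; see [Be], [N], [Ra]. To our knowledge, no converse was known.

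**Ideas that we borrow.** The extension of the primitive cohomology of $X$ by the vanishing cohomology of $D$ underlies the classical normal function of a primitive class. Green and Griffiths [GG], and Brosnan, Fang, Nie and Pearlstein [BFNP], relate its singularities over $\mathbb C$ to the Hodge conjecture. Here we study its ramification at $p$.

Producing homologically trivial cycles on powers of a variety from identities of multilinear algebra is also a known device. It appears in the modified diagonal of Gross and Schoen [GS], in the work of Kimura [Kim], and in van Dobben de Bruyn's treatment of ranks of correspondences [vD].

### The approach used

Put $U=X\smallsetminus D$. There is an exact sequence
$$0\longrightarrow Q\longrightarrow H^n_c(U)\longrightarrow P\longrightarrow0, \tag{$*$}$$
where
$$P=\ker\big(H^n(X)\to H^n(D)\big),\qquad Q=\operatorname{coker}\big(H^{n-1}(X)\to H^{n-1}(D)\big).$$

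- For a good pair, $H^n_c(U)$ satisfies the injectivity half of the weight–monodromy conjecture. This is a direct combination of Artin vanishing with the description of nearby cycles in [RZ], and we claim no novelty for it. If $(*)$ splits under inertia, the property passes to $P$, and duality gives the other half.
- One would like to see $(*)$ as the Abel–Jacobi class of the graph of $D\hookrightarrow X$. But this graph is not homologically trivial, and the usual way of correcting it requires the standard conjectures. We use instead a combination of permutations of its $k$-th power, where $k$ is the first degree in which the permutations satisfy a linear relation on the image of $H^\bullet(X)\to H^\bullet(D)$. The relation kills the cohomology class. The minimality of $k$ ensures that the Abel–Jacobi class still determines whether $(*)$ splits.
- To pass to number fields we use Kisin's theorem on local constancy of Galois representations.

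### Description of the different parts

Part I bounds the weights of $H^n_c(U)$. Part II constructs the cycle and computes the part of its Abel–Jacobi class that we need; it is independent of Part I. Part III globalizes the pair $(X,D)$ and proves the three statements above.

---

# Part I. Weights in the cohomology of the complement of a hyperplane section

## 1. Weights and monodromy

### 1.1. Definitions

Let $K$ be a $p$-adic field with residue field $\mathbb F_q$, absolute Galois group $G_K$ and inertia group $I$. Fix a lift $\Phi\in G_K$ of the geometric Frobenius and a continuous surjection $t:I\to\mathbb Z_\ell$. Representations are continuous and finite-dimensional over $\mathbb Q_\ell$.

On a representation $V$ of $G_K$, an open subgroup of $I$ acts by $g\mapsto\exp(t(g)N)$, where $N$ is nilpotent and $N\Phi=q\Phi N$. The subspaces $\ker N^j$ are subrepresentations. Every $I$-equivariant map commutes with $N$.

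We call $V$ *mixed* if the eigenvalues of $\Phi$ are $q$-Weil numbers of integral weights. Then $V=\bigoplus_w V_w$, where $V_w$ is the sum of the generalized eigenspaces of weight $w$, and $NV_w\subset V_{w-2}$. The weights that occur do not depend on $\Phi$, and do not change under a finite extension of $K$ [D2, 1.7].

**Definition 1.1.** Let $V$ be mixed and let $m\in\mathbb Z$.

- $V$ is *pure of weight $m$* if $N^j:V_{m+j}\to V_{m-j}$ is bijective for all $j\ge1$.
- $V$ is *bounded by $m$* if, for all $j\ge1$, the weights of $\ker N^j$ are less than $m+j$.

The weight–monodromy conjecture for $X$ says that $H^i(X)$ is pure of weight $i$ for every $i$. Both properties can be checked after a finite extension of $K$. Purity passes to direct summands, and is compatible with duals, Tate twists and tensor products [D2, 1.6.9]. For an interpretation of purity as a semistability condition, see [E].

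### 1.2. Two lemmas

**Lemma 1.2.** *Let $V$ be mixed.*

1. *$V$ is bounded by $m$ if and only if $N^j$ is injective on $V_{m+j}$ for every $j\ge1$.*
2. *Being bounded by $m$ passes to subrepresentations and direct sums. If $V$ is bounded by $m$, then $V(-1)$ is bounded by $m+2$.*
3. *If $V$ is bounded by $m$ and $V\simeq V^\vee(-m)$, then $V$ is pure of weight $m$.*
4. *Let $V\to V'$ be a surjection of representations of $G_K$ that has an $I$-equivariant section. If $V$ is bounded by $m$, so is $V'$.*

*Proof.* (1) The condition is clearly necessary. Suppose it holds, and let $w\ge m+j$. Then $N^{w-m}$ is injective on $V_w$, hence so is $N^j$. Thus $\ker N^j$ has no weight $w$.

(2) is immediate.

(3) The duality gives $\dim V_{m+j}=\dim V_{m-j}$, and we conclude by (1).

(4) Let $s$ be an $I$-equivariant section. Write $s=\sum_d s_d$ with $s_d(V'_w)\subset V_{w+d}$. The map $s$ commutes with $N$, and $N$ is homogeneous, so each $s_d$ commutes with $N$. The projection $V\to V'$ preserves weights, so $s_0$ is again a section.

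If $x\in V'_{m+j}$ and $N^jx=0$, then $s_0x\in V_{m+j}$ is killed by $N^j$. Hence $s_0x=0$ and $x=0$. We conclude by (1). ∎

**Lemma 1.3.** *If $V$ is pure of weight $-1$, then $H^1(K,V)=0$.*

*Proof.* By Lemma 1.2(1), the weights of $\ker N$ are negative. Since $V^I\subset\ker N$, we get $H^0(K,V)=0$. The representation $V^\vee(1)$ is also pure of weight $-1$, so $H^2(K,V)=0$ by local duality. The Euler characteristic of $V$ is zero because $\ell\ne p$. ∎

## 2. Good pairs

### 2.1. Definition and existence

A scheme $\mathcal X$ over $\mathcal O_K$ is *strictly semistable of relative dimension $n$* if it is Zariski locally étale over
$$\operatorname{Spec}\mathcal O_K[t_0,\dots,t_n]/(t_0\cdots t_r-\varpi)$$
for some $r\le n$, where $\varpi$ is a uniformizer. Let $Y$ be its geometric special fibre. Let $Y^{(m)}$ be the disjoint union of the intersections of $m+1$ distinct components of $Y$. It is smooth of dimension $n-m$. Write $\rho_m:Y^{(m)}\to Y$ for the natural map.

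**Definition 2.1.** A *good pair of dimension $n\ge1$* consists of:

- a strictly semistable closed subscheme $\mathcal X\subset\mathbb P^M_{\mathcal O_K}$ of relative dimension $n$;
- its intersection $\mathcal D$ with a hyperplane whose reduction is transverse to every $Y^{(m)}$.

We write $X$ and $D$ for the generic fibres, and put $U=X\smallsetminus D$.

At a closed point of $\mathcal D$, transversality lets us choose the étale coordinates above with $r<n$ and $\mathcal D=\{t_n=0\}$. In particular $D$ is smooth.

**Lemma 2.2.** *Let $X_0$ be a smooth projective geometrically connected variety of dimension $n\ge1$ over $K$. After a finite extension of $K$, there is a good pair $(\mathcal X,\mathcal D)$ and an alteration $X\to X_0$. The induced maps $H^i(X_0)\to H^i(X)$ are injective.*

*Proof.* The projective strictly semistable scheme $\mathcal X$ and the alteration are given by [dJ, 6.5]. By Bertini's theorem, some hyperplane over $\overline{\mathbb F}_q$ is transverse to all the $Y^{(m)}$. Lift it after an unramified extension. Finally, pull-back followed by push-forward is multiplication by the degree of the alteration. ∎

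### 2.2. Reminders on nearby cycles

Put $\Psi=R\Psi\,\mathbb Q_\ell[n]$, a complex on $Y$ with an action of $G_K$. We use the following result of Rapoport and Zink [RZ], in the form given by T. Saito [Sa, §2].

*The complex $\Psi$ is perverse. The group $I$ acts on it by $g\mapsto\exp(t(g)N)$ for a nilpotent endomorphism $N$. The monodromy filtration*
$$M_r=\sum_{a-b=r,\ a,b\ge0}\ker N^{a+1}\cap\operatorname{im}N^b$$
*has graded pieces*
$$\operatorname{gr}^M_r\Psi\simeq\bigoplus_{a-b=r,\ a,b\ge0}(\rho_{a+b})_*\mathbb Q_\ell(-a)[n-a-b], \tag{1}$$
*compatibly with $G_K$.*

Taking $b=0$ in the definition of $M$ shows that $\ker N^j\subset M_{j-1}$.

### 2.3. The bound

**Proposition 2.3.** *For a good pair of dimension $n$, the representation $H^n_c(U)$ is mixed and bounded by $n$.*

*Proof.* Near a closed point of $\mathcal D$, both $\mathcal X$ and $\mathcal D$ are smooth over
$$\operatorname{Spec}\mathcal O_K[t_0,\dots,t_{n-1}]/(t_0\cdots t_r-\varpi).$$
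By smooth base change, the nearby cycles of $\mathcal X$ therefore restrict to those of $\mathcal D$. So the nearby cycles of the extension by zero of $\mathbb Q_{\ell,U}$ vanish along $\mathcal D$. Put $Y^\circ=Y\smallsetminus\mathcal D_{\overline{\mathbb F}_q}$. Proper base change gives a $G_K$-equivariant isomorphism
$$H^n_c(U)\simeq H^0_c(Y^\circ,\Psi).$$

The scheme $Y^\circ$ is affine. By Artin vanishing [BBD, 4.1], $H^i_c(Y^\circ,\mathcal F)=0$ for $i<0$ and $\mathcal F$ perverse. Hence the functor $T=H^0_c(Y^\circ,-)$ is left exact on perverse sheaves, and
$$\ker\big(N^j\text{ on }T(\Psi)\big)=T(\ker N^j)\subset T(M_{j-1}).$$

By (1), $T(\operatorname{gr}_r^M\Psi)$ is the sum of the spaces
$$H_c^{\,n-a-b}\big(\rho_{a+b}^{-1}(Y^\circ),\mathbb Q_\ell\big)(-a),\qquad a-b=r.$$
By [D2, 3.3.4], these are mixed of weights at most $(n-a-b)+2a=n+r$. Left exactness and induction on $r$ show that $T(M_r)$ is mixed of weights at most $n+r$.

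For large $r$ this shows that $T(\Psi)$ is mixed. For $r=j-1$ it gives the required bound. ∎

---

# Part II. A cycle attached to a hyperplane section

In this part, $X$ is a non-empty smooth projective variety of dimension $n\ge1$ over a field of characteristic $0$, and $\iota:D\hookrightarrow X$ is a smooth hyperplane section. No assumption is made on the reduction of $X$.

## 3. Reminders

### 3.1. The Lefschetz theorems

Let $L=\iota_*\iota^*$ be the Lefschetz operator. Let $W\subset H^\bullet(D)$ be the image of $\iota^*$. It is a non-zero graded vector space.

**Lemma 3.1.**

1. *There is a graded Galois-equivariant map $s:H^\bullet(D)\to H^\bullet(X)$ such that $\iota^*s\,\iota^*=\iota^*$.*
2. *The space $P$ is the primitive part of $H^n(X)$. We have $H^n(X)\simeq P\oplus H^{n-2}(X)(-1)$ and $P\simeq P^\vee(-n)$.*
3. *The dimension of $W^i$ is $b_i(X)$ for $i<n$, and $b_{i+2}(X)$ for $i\ge n$.*

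*Proof.* Suppose $i<n$. The hard Lefschetz isomorphism on $H^i(X)$ factors as
$$L^{n-i}=(L^{n-i-1}\iota_*)\circ\iota^*.$$
So $\iota^*$ has an equivariant left inverse in degree $i$.

Suppose $i\ge n$. By weak Lefschetz and duality, $\iota_*:H^i(D)\to H^{i+2}(X)(1)$ is an isomorphism. By hard Lefschetz, $L:H^i(X)\to H^{i+2}(X)(1)$ has an equivariant right inverse. So $\iota^*$ has an equivariant right inverse in degree $i$, and $\ker\iota^*=\ker L$ in that degree.

This proves (1) and (3), and identifies $P$. The rest of (2) is the Lefschetz decomposition, which is orthogonal for the cup product. ∎

### 3.2. Complexes of representations of inertia

Suppose that the base field is a $p$-adic field $K$, with maximal unramified extension $K^{\rm ur}$. Let
$$\mathfrak D=D^b_c(\operatorname{Spec}K^{\rm ur},\mathbb Q_\ell).$$
This is a symmetric monoidal triangulated category whose heart is the category of representations of $I$. For a smooth projective variety $\pi:Z\to\operatorname{Spec}K$, let $R(Z)\in\mathfrak D$ be the restriction of $R\pi_*\mathbb Q_\ell$. Its cohomology objects are the $H^i(Z)$. We use four standard facts.

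**(R1)** For representations $V,V'$ of $I$,
$$\operatorname{Hom}_{\mathfrak D}(V,V'[i])=H^i\big(I,\operatorname{Hom}(V,V')\big).$$
We denote this group by $\operatorname{Ext}^i_I(V,V')$. It vanishes for $i\ge2$, because $\operatorname{cd}_\ell I=1$. Consequently every object $A$ admits an isomorphism $A\simeq\bigoplus_iH^i(A)[-i]$ that induces the identity on cohomology.

**(R2)** The Künneth isomorphism $R(Z^k)\simeq R(Z)^{\otimes k}$ identifies permutations of the factors of $Z^k$ with the action of the symmetric group $\mathfrak S_k$ given by the commutativity constraint.

**(R3)** Let $A,B$ be smooth and projective, with $\dim A=d$. Poincaré duality and the Künneth formula give
$$H^{2d}\big((B\times A)_{K^{\rm ur}},\mathbb Q_\ell(d)\big)\simeq\operatorname{Hom}_{\mathfrak D}\big(R(A),R(B)\big).$$
The class of the graph of a morphism $g:B\to A$ corresponds to $g^*$. The analogous statement holds over an algebraically closed field.

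**(R4)** There is an exact sequence
$$0\to H^1\big(I,H^{2r-1}(Z)(r)\big)\to H^{2r}\big(Z_{K^{\rm ur}},\mathbb Q_\ell(r)\big)\to H^{2r}(Z)(r)^I\to0 .$$
For a homologically trivial cycle $z$, the class of $z$ in the middle term is the image of $\mathrm{AJ}(z)|_I$. So $\mathrm{AJ}(z)$ is unramified if and only if this class is zero.

## 4. A lemma of linear algebra

The group $\mathfrak S_k$ acts on the $k$-th tensor power of a graded vector space, with the Koszul sign rule. For $\alpha=\sum_\sigma a_\sigma\sigma\in\mathbb Q[\mathfrak S_k]$, put
$$\alpha_0=\sum_{\sigma(k)=k}a_\sigma\sigma\in\mathbb Q[\mathfrak S_{k-1}].$$

**Lemma 4.1.** *Let $W$ be a non-zero finite-dimensional graded $\mathbb Q_\ell$-vector space. There are $k\ge2$ and $\alpha\in\mathbb Z[\mathfrak S_k]$ such that $\alpha$ acts as zero on $W^{\otimes k}$, while $\alpha_0$ does not act as zero on $W^{\otimes(k-1)}$. They can be chosen to depend only on the dimensions of the even and odd parts of $W$.*

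*Proof.* Let $d=\dim W$. In a basis of tensors formed from a homogeneous basis of $W$, the action is given by a homomorphism
$$\mathbb Q[\mathfrak S_k]\longrightarrow M_{d^k}(\mathbb Q),$$
which depends only on the even and odd dimensions. It is injective for $k=1$, and it is not injective once $k!>d^{2k}$.

Let $k$ be the least integer for which it is not injective. Its kernel is a non-zero ideal. Multiplying a non-zero element of the kernel by a permutation and by an integer, we obtain $\alpha\in\mathbb Z[\mathfrak S_k]$ in the kernel with $a_{\rm id}\ne0$. Then $\alpha_0\ne0$. By the minimality of $k$, it acts non-trivially on $W^{\otimes(k-1)}$. ∎

## 5. The cycle and its Abel–Jacobi class

### 5.1. Definition

Apply Lemma 4.1 to $W=\operatorname{im}\iota^*$, and fix $k$ and $\alpha=\sum a_\sigma\sigma$. By Lemma 3.1(3), they can be chosen in terms of the Betti numbers of $X$ alone. In particular they do not depend on $\ell$.

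For $\sigma\in\mathfrak S_k$, let $g_\sigma:D^k\to X^k$ be the composite of $\iota^k$ with the permutation of the factors for which $g_\sigma^*=\sigma\circ(\iota^*)^{\otimes k}$.

**Definition 5.1.** We put
$$z(X,D)=\sum_{\sigma\in\mathfrak S_k}a_\sigma\,[\text{graph of }g_\sigma].$$
This is a cycle of codimension $kn$ on $D^k\times X^k$, defined over the base field.

On geometric cohomology it induces $\alpha\circ(\iota^*)^{\otimes k}$. This map is zero, because $\alpha$ kills $W^{\otimes k}$. By (R3), **the cycle $z(X,D)$ is homologically trivial.**

**Example 5.2.** Let $X$ be a geometrically connected curve with Jacobian $J$. Then $W=\mathbb Q_\ell$, and we can take $k=2$ and $\alpha=1-(12)$. Above a point $(x,y)$ of $D^2$, the cycle is the zero-cycle $(x,y)-(y,x)$ on $X^2$. Its image in $J^2$ is $(x-y,\,y-x)$.

Over a $p$-adic field, its Abel–Jacobi class vanishes, because the group of rational points of $J$ has an open pro-$p$ subgroup of finite index. Theorem B then gives back the classical case of curves.

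### 5.2. The theorem

**Theorem 5.3.** *Suppose that $(X,D)$ is defined over a $p$-adic field $K$. If $\mathrm{AJ}(z(X,D))$ is unramified, the surjection $H^n_c(U)\to P$ has an $I$-equivariant section.*

*Proof.* Using (R1), choose isomorphisms
$$R(X)\simeq\bigoplus_iH^i(X)[-i],\qquad R(D)\simeq\bigoplus_iH^i(D)[-i]$$
that induce the identity on cohomology. Let $f:R(X)\to R(D)$ be the restriction morphism. By (R1) we can write
$$f=f_0+f_1,$$
where $f_0$ is the graded map $\iota^*$ and $f_1$ has components in $\operatorname{Ext}^1_I(H^i(X),H^{i-1}(D))$.

Let
$$u:P[-n]\to R(X),\qquad v:R(D)\to Q[-n+1]$$
be the inclusion and the projection given by the chosen decompositions. By the definitions of $P$ and $Q$,
$$f_0u=0,\qquad vf_0=0. \tag{2}$$
Put $e=vf_1u\in\operatorname{Ext}^1_I(P,Q)$. We show that $e=0$, and then construct the section.

**First step: a component of the cycle class.** By (R2), (R3) and (R4), the hypothesis says that
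$$\alpha\circ f^{\otimes k}:R(X)^{\otimes k}\longrightarrow R(D)^{\otimes k}$$
is zero. We compose this morphism with $u$ and $v$ in the last tensor factor.

By (2), $fu=f_1u$. A tensor product containing two factors $f_1$ has its components in groups $\operatorname{Ext}_I^{i}$ with $i\ge2$, so it vanishes. Therefore
$$f^{\otimes k}\circ(\mathrm{id}\otimes u)=f_0^{\otimes(k-1)}\otimes f_1u .$$

Now compose with $(\mathrm{id}\otimes v)\circ\sigma$. If $\sigma(k)\ne k$, the permutation moves one of the factors $f_0$ into the last position, and the result is zero by (2). If $\sigma(k)=k$, the result is $(\sigma\circ f_0^{\otimes(k-1)})\otimes e$. Summing over $\sigma$, we obtain
$$0=(\mathrm{id}\otimes v)\circ\alpha\circ f^{\otimes k}\circ(\mathrm{id}\otimes u)=\beta\otimes e, \tag{3}$$
where
$$\beta=\alpha_0\circ f_0^{\otimes(k-1)}:H^\bullet(X)^{\otimes(k-1)}\longrightarrow H^\bullet(D)^{\otimes(k-1)} .$$
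The image of $\beta$ is $\alpha_0W^{\otimes(k-1)}$. So $\beta\ne0$ by Lemma 4.1.

**Second step: $e=0$.** The algebra $\mathbb Q[\mathfrak S_{k-1}]$ is semisimple, so it contains an element $\gamma$ with $\alpha_0\gamma\alpha_0=\alpha_0$. With $s$ as in Lemma 3.1, put
$$\beta'=s^{\otimes(k-1)}\circ\gamma .$$
Permutations commute with tensor powers of graded maps. Hence
$$\beta\beta'\beta=(\alpha_0\gamma\alpha_0)\circ(f_0sf_0)^{\otimes(k-1)}=\beta .$$
So $\beta\beta'$ is a non-zero graded $I$-equivariant idempotent.

Let $V$ be a non-zero homogeneous component of its image, of degree $m$. It is a direct summand of $H^\bullet(D)^{\otimes(k-1)}$. If $i_V$ and $r_V$ denote the inclusion and a retraction, then
$$r_V\circ\beta\circ(\beta'i_V)=\mathrm{id}_{V[-m]}.$$
Thus (3) gives $\mathrm{id}_V\otimes e=0$. In other words, $e$ is killed by the map
$$H^1\big(I,\operatorname{Hom}(P,Q)\big)\longrightarrow H^1\big(I,\operatorname{End}(V)\otimes\operatorname{Hom}(P,Q)\big)$$
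induced by $1\mapsto\mathrm{id}_V$. This map has a left inverse, induced by $(\dim V)^{-1}\operatorname{tr}$. Therefore $e=0$.

**Third step: the section.** The morphism $fu=f_1u$ is an element of $\operatorname{Ext}^1_I(P,H^{n-1}(D))$. Its image in $\operatorname{Ext}^1_I(P,Q)$ is $e=0$. The sequence
$$0\to H^{n-1}(X)\to H^{n-1}(D)\to Q\to0$$
is exact, so $fu=f_0w$ for some
$$w:P[-n]\to H^{n-1}(X)[-n+1]\subset R(X).$$
The composite $f_1w$ lies in $\operatorname{Ext}^2_I(P,H^{n-2}(D))=0$. Hence $f(u-w)=0$.

Let $R_c(U)\in\mathfrak D$ be the complex of cohomology with compact support of $U$. The distinguished triangle
$$R_c(U)\longrightarrow R(X)\xrightarrow{\ f\ }R(D)\longrightarrow$$
shows that $u-w$ lifts to a morphism $P[-n]\to R_c(U)$. The morphism $w$ induces zero on cohomology. So the lift induces in degree $n$ an $I$-equivariant section of $H^n_c(U)\to P$. ∎

---

# Part III. Application to the weight–monodromy conjecture

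## 6. Construction of global pairs from local pairs

We use the following theorem of Kisin [Kis].

*Let $S$ be a smooth variety over a $p$-adic field $K$, and let $\mathcal L$ be a lisse $\mathbb Q_\ell$-sheaf on $S$, with $\ell\ne p$. Then the isomorphism class of the $G_K$-representation $\mathcal L_x$ is a locally constant function of $x\in S(K)$, for the $p$-adic topology.*

**Lemma 6.1.** *Let $X$ be a smooth projective variety of dimension $n\ge1$ over a $p$-adic field $K$, with a smooth hyperplane section $D$. There is a number field $F$, dense in $K$, and a pair $(X',D')$ of the same kind over $F$, such that*
$$H^n_c(X'\smallsetminus D')\simeq H^n_c(X\smallsetminus D),\qquad P'\simeq P$$
*as representations of $G_K$. Here $P'$ is the primitive part of $H^n(X')$.*

*Proof.* Choose a finitely generated $\mathbb Q$-subalgebra $A\subset K$ over which the embedded pair $(X,D)$ is defined. After localizing $A$, we may assume that $S=\operatorname{Spec}A$ is étale over an affine space $\mathbb A^m_{\mathbb Q}$. We may also assume that the pair comes from a smooth projective family $\mathbf X\to S$ with a relative hyperplane section $\mathbf D$ smooth over $S$. The inclusion $A\subset K$ is a point $x_0\in S(K)$, with fibre $(X,D)$.

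The higher direct images of $\mathbb Q_\ell$ for $\mathbf X$ and $\mathbf D$ are lisse. By the long exact sequence of the pair, there are therefore lisse sheaves on $S$ whose stalks are $H^n_c(\mathbf X_x\smallsetminus\mathbf D_x)$ and the primitive part of $H^n(\mathbf X_x)$. By Kisin's theorem, both representations have constant isomorphism class on a neighbourhood of $x_0$ in $S(K)$.

The map $S(K)\to K^m$ is a local homeomorphism, and the elements of $K$ algebraic over $\mathbb Q$ are dense in $K$. So this neighbourhood contains a point $x$ defined over a number field $F\subset K$. Enlarge $F$ until it is dense in $K$, and take for $(X',D')$ the fibre at $x$. ∎

## 7. The main theorems

### 7.1. Proof of Theorem B

(1) By Proposition 2.3, $H^n_c(U)$ is bounded by $n$. By Theorem 5.3 and Lemma 1.2(4), so is $P$. Since $P\simeq P^\vee(-n)$, Lemma 1.2(3) shows that $P$ is pure of weight $n$.

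(2) The conjecture holds in dimension at most $2$ by [RZ] and [dJ], so the hypothesis on $D$ is satisfied when $n\le3$.

Suppose that $D$ satisfies the conjecture. For $i<n$, the space $H^i(X)$ is a direct summand of $H^i(D)$, hence is pure of weight $i$. For $i>n$ it is pure of weight $i$ by duality. If $\mathrm{AJ}(z(X,D))=0$, then $H^n(X)\simeq P\oplus H^{n-2}(X)(-1)$ is pure of weight $n$ by (1).

Conversely, if $X$ and $D$ satisfy the conjecture, so does $D^k\times X^k$, by the Künneth formula. Then $H^{2kn-1}(D^k\times X^k)(kn)$ is pure of weight $-1$, and $\mathrm{AJ}(z(X,D))=0$ by Lemma 1.3. ∎

### 7.2. Proof of Theorem A

The implication (a)$\Rightarrow$(b) is Lemma 1.3. The implication (b)$\Rightarrow$(c) is trivial, and (c)$\Rightarrow$(d) follows by base change to the completions.

Assume (d). We prove the following by induction on $n$.

> $(\mathrm H_n)$ For every smooth projective variety $X$ over a $p$-adic field, $H^n(X)$ is mixed and bounded by $n$.

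This suffices. Poincaré duality and hard Lefschetz give $H^n(X)\simeq H^n(X)^\vee(-n)$, so $(\mathrm H_n)$ implies purity by Lemma 1.2(3).

The assertion $(\mathrm H_0)$ is clear. Let $n\ge1$. We may extend $K$, and assume that $X$ is geometrically connected of dimension $d$.

- If $d<n$, hard Lefschetz gives $H^n(X)\simeq H^{2d-n}(X)(d-n)$, with $2d-n<n$. The induction hypothesis and Lemma 1.2(2) apply.
- If $d>n$, weak Lefschetz embeds $H^n(X)$ in the cohomology of a smooth linear section of dimension $n$. By Lemma 1.2(2), we may replace $X$ by this section.
- If $d=n$, Lemmas 2.2 and 1.2(2) reduce us to the case where $(X,D)$ is the generic fibre of a good pair.

In this last case, $H^n(X)\simeq P\oplus H^{n-2}(X)(-1)$. The second summand is bounded by $n$, by induction. It remains to treat $P$.

Take $F$ and $(X',D')$ as in Lemma 6.1. The inclusion $F\subset K$ defines a place above $p$, with completion $K$. The cycle $z(X',D')$ is defined over $F$ and is homologically trivial. By (d), its Abel–Jacobi class is unramified at this place. By Theorem 5.3, the surjection
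$$H^n_c(X'\smallsetminus D')\longrightarrow P'$$
has an $I$-equivariant section.

Its source is isomorphic to $H^n_c(X\smallsetminus D)$, which is mixed and bounded by $n$ by Proposition 2.3. By Lemma 1.2(4), $P\simeq P'$ is bounded by $n$. This proves $(\mathrm H_n)$, and hence (a). ∎

### 7.3. Proof of Corollary C

We verify (c). Whether an Abel–Jacobi class is unramified can be checked after a finite extension of $K$. It can also be checked after pull-back by an alteration between smooth projective varieties, since push-forward recovers a non-zero multiple of the class. By [dJ, 6.5], we may therefore assume that the cycle $z$, of codimension $r$, lies on the generic fibre $Z$ of a projective strictly semistable scheme $\mathcal Z$.

Let $Y$ be the geometric special fibre, and let $\tilde z$ be an extension of $z$ as in the hypothesis. Its class gives a Frobenius-invariant element
$$c\in H^{2r}(Y,\mathbb Q_\ell(r))$$
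that vanishes on $Y^{(0)}$. The Mayer–Vietoris spectral sequence
$$H^b(Y^{(a)},\mathbb Q_\ell)\Rightarrow H^{a+b}(Y,\mathbb Q_\ell)$$
and the Weil conjectures show that the kernel of $H^{2r}(Y,\mathbb Q_\ell(r))\to H^{2r}(Y^{(0)},\mathbb Q_\ell(r))$ has negative weights. Hence $c=0$.

By proper base change, the class of $\tilde z$ vanishes on $\mathcal Z_{\mathcal O_{K^{\rm ur}}}$. So the class of $z$ vanishes on $Z_{K^{\rm ur}}$, and $\mathrm{AJ}(z)$ is unramified by (R4). Theorem A now gives (a). ∎
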